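\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fo{{\mathfrak o}}
\def\fp{{\mathfrak p}}
\def\fS{{\mathfrak S}}
\def\CB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\CK{{\mathcal K}}
\def\one{{\mathbf 1}}
\def\eps{{\varepsilon}}
\def\labelenumi{{\rm(\roman{enumi})}}

\begin{document}
\title{Values of quadratic forms over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limiting distribution of the values at $S$-integral points of a quadratic form of polar rank at least $5$ over a global function field and, in odd characteristic, of a nonsingular system of $m$ forms in more than $4m$ variables. In characteristic $2$, we determine which of these forms have dense values.
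\end{abstract}

\section*{Introduction}

Let $F$ be a global function field of characteristic $p$, let $S$ be a non-empty finite set of places of $F$, and let $A$ be the ring of $S$-integers, a lattice in $K=\prod_{v\in S}F_v$. Over the real numbers, a nondegenerate indefinite quadratic form in at least three variables has dense values at integral points, unless it is proportional to a rational form. This is the Oppenheim conjecture, proved by Margulis \cite{Ma}. Borel and Prasad \cite{BP} extended it to $S$-integers of number fields. Eskin, Margulis and Mozes \cite{EMM} showed that from five variables on the values are even equidistributed; see \cite{HLM} for an $S$-arithmetic version.

Much less is known over $K$. Mohammadi \cite{Mo} proved the analogue of Margulis's theorem in odd characteristic, and diagonal forms have been treated by the Davenport--Heilbronn method \cite{Hs,Sp}. For systems of $m$ quadratic forms, the results we know of concern rational coefficients. Lee's version \cite{Le} of Birch's theorem needs a number $n$ of variables quadratic in $m$. Rydin Myerson \cite{RM} reached $n\ge 9m$ for nonsingular systems over $\mathbb Q$, and his method was carried over to $\mathbb F_q(t)$ in \cite{BVY}; M\"uller \cite{Mu} has a comparable range for irrational real systems. For two forms over $\mathbb F_q(t)$, with $q$ odd, Vishe \cite{Vi} reached $n\ge9$. We prove here one asymptotic formula, for every $F$ and $S$, which applies to rational and irrational coefficients alike and requires no Diophantine condition. In odd characteristic it holds for all nonsingular systems with $n\ge 4m+1$.

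In characteristic $2$, irrationality does not imply density, however large $n$ may be. Take $A=\mathbb F_2[t]$, an irrational $\theta\in K=\mathbb F_2((t^{-1}))$, and the form
$$x_1y_1+\dots+x_ry_r+\theta^2x_1^2 .$$
Each of its values is a polynomial plus a square, so has no term in $t^{-1}$. We show that all failures are of this kind. Write $K^{(2)}$ for the set of squares in $K$. A single form $Q$, whose polar form has rank at least $5$ at each place of $S$, is of one of three types (Corollary~\ref{single}):
\begin{itemize}
\item[(I)] Some multiple $cQ$, with $c\in K^\times$, has coefficients in $F$. The set $Q(A^n)$ is discrete.
\item[(II)] We have $p=2$, the form is not of type (I), and some $cQ$ is the sum of a form over $F$ and the square of a linear form over $K$. The closure of $Q(A^n)$ is $Q(A^n)+c^{-1}K^{(2)}$, a set of measure zero with no isolated point.
\item[(III)] For every other form, the values are equidistributed in $K$.
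\end{itemize}

The proof rests on a count of bilinear forms. By Fourier inversion we have to integrate, over $\alpha\in K^m$, a Gauss sum attached to the combination $\alpha\cdot Q$. If the constant field has $q$ elements, the normalized sum is at most $q^{-\rho/2}$, where $\rho$ is the rank of a bilinear form on a Riemann--Roch space. So we need the number of $\alpha$ with $\rho\le D$ to grow more slowly than $q^{D/2}$, uniformly in that space. This is Proposition~\ref{count}. We expand $\alpha$ a block of digits at a time. An inequality of linear algebra compares any two continuations of a given expansion, and after averaging over unbalanced pairs of Riemann--Roch spaces it says that the rank is almost convex (\S\ref{Sconvex}). The count then reduces to the convergence of a local series. Once it is known, only the $\alpha$ of bounded rank matter, and their contribution is computed exactly in \S\ref{Sproof}.

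Three remarks are in order. First, the averaging does the work of the system of inequalities in \cite{EMM}, which was applied to theta sums in \cite{BGHM}, following \cite{Go}. The gap argument in \S\ref{Sgap} is an analogue of those in \cite{BG} and \cite{RM}.

Second, the rank $5$ cannot be lowered in the asymptotic formula, since the number of zeros of $x_1x_2-x_3x_4$ carries an extra logarithm. The question of density still makes sense for smaller rank, and we do not answer it. In particular, as polar forms are alternating when $p=2$, our results in that case begin with six variables.

Last, for rational systems we obtain the Hardy--Littlewood formula and weak approximation (Corollary~\ref{systems}). The range $n>4m$ is the one in which the theorems of Lang and Nagata guarantee a rational point.

\section*{Notation}

The field $F$ has genus $g$ and constant field $k$, with $q$ elements. For $v\in S$ we write $\fo_v,\fp_v,k_v$ for the ring of integers of $F_v$, its maximal ideal and its residue field. The valuation $\ord_v$ of a vector or matrix is the least valuation of its entries. We fix $\varpi\in F$ which is a uniformizer at every $v\in S$, so that $F_v=k_v((\varpi))$.

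All divisors $X=\sum X_vv$ are supported on $S$, and $\one=\sum_{v\in S}v$. We call $X$ \emph{large} if every $X_v$ is large. Put
$$\fb(X)=\prod_{v\in S}\fp_v^{-X_v},\qquad L(X)=A\cap\fb(X).$$
By Riemann--Roch, if $\deg X>2g-2$ then $K=A+\fb(X)$ and $\dim_kL(X)=\deg X+1-g$. If $\fa$ is a non-zero ideal of $A$, then $K=\fa+\fb(X)$ for large $X$.

For $x\in F_v$, let $\res_vx$ be the trace to $k$ of the coefficient of $\varpi^{-1}$ in $x$. Put $\res=\sum_{v\in S}\res_v$ and $\psi=\psi_k\circ\res$, where $\psi_k(a)=\exp(2\pi i\,\mathrm{Tr}_{k/\mathbb F_p}(a)/p)$. For the pairing $\psi(xy)$ on $K$, we have $\fb(X)^\perp=\fb(-X)$, and the annihilator of a fractional ideal of $A$ is a fractional ideal. We give $\fb(0)$ volume $1$. A \emph{test function} is locally constant with compact support, and its Fourier transform is normalized by $\phi(\xi)=\int\hat\phi(\alpha)\psi(\alpha\cdot\xi)\,d\alpha$.

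Throughout, $Q=(Q_1,\dots,Q_m)$ is a system of quadratic forms in $n$ variables with coefficients in $K$. A form is \emph{rational} if its coefficients lie in $F$, embedded diagonally. For $\alpha$ in $K^m$ or $F_v^m$, we denote by $B_\alpha$ both the polar form
$$B_\alpha(x,y)=\alpha\cdot\bigl(Q(x+y)-Q(x)-Q(y)\bigr)$$
and its matrix. We always assume one of the following:
\begin{itemize}
\item[(R)] for each $v\in S$ and each non-zero $\alpha\in F_v^m$, the rank of $B_\alpha$ exceeds $4m$;
\item[(N)] $p$ is odd, $n>4m$, and $Q$ is \emph{nonsingular}: for each $v\in S$, the differentials of the $Q_i$ are independent at every non-zero common zero in $\overline F_v^{\,n}$.
\end{itemize}
Multiplying $Q$ by an element of $K^\times$ does not affect Theorem~\ref{main}. So, except in \S\ref{SSigma} and \S\ref{Smain}, we take the coefficients of $Q$ in $\fb(0)$.

\section{Generalities on Gauss sums}

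\subsection{Two ranks}

We start with the usual estimate.

\begin{Lemma}\label{weyl}
Let $b$ be a bilinear form on a finite-dimensional $k$-space $U$. Let $\chi:U\to\mathbb C$ have modulus $1$ and satisfy $\chi(x+y)\chi(0)=\chi(x)\chi(y)\psi_k(b(x,y))$. Then the mean of $\chi$ has modulus at most $q^{-\rk b/2}$.
\end{Lemma}

\begin{proof}
The square of this modulus is the mean of $\chi(x+y)\overline{\chi(x)}$ over $U\times U$. The mean over $x$ vanishes unless $b(U,y)=0$.
\end{proof}

For $B\in M_l(K)$ and divisors $X,Y$, let $\rho(X,Y;B)$ be the rank of the $k$-bilinear form $\res({}^txBy)$ on $L(X)^l\times L(Y)^l$. It depends only on $B$ modulo $M_l(\fb(-X-Y))$. When $X$ or $Y$ is increased by $v$, it increases by an amount between $0$ and $l\deg v$. We abbreviate
$$\rho_N(\alpha)=\rho(N,N;B_\alpha).$$
This is constant on each coset of $\fb(-2N)^m$ in $K^m$. We call these cosets \emph{$N$-cells}.

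For $B\in M_l(F_v)$, let $\delta_v(B)$ be the rank of the $k$-bilinear form $\res_v({}^txBy)$ on $\fo_v^l\times\fo_v^l$. If the elementary divisors of $B$ have valuations $e_i\in\mathbb Z\cup\{\infty\}$, then
\begin{equation}\label{delta}
\delta_v(B)=\deg v\,\sum_i\max(0,-e_i).
\end{equation}

\begin{Lemma}\label{corner}
Let $d\ge0$, and suppose that $X-dv$ and $Y-dv$ have degree greater than $2g-2$. If $B$ has entries in $\fb(dv-X-Y)$, then
$$\rho(X,Y;B)=\delta_v(\varpi^{-X_v-Y_v}B_v).$$
\end{Lemma}

\begin{proof}
On $\fb(X)^l\times\fb(Y)^l$, only the place $v$ contributes to $\res({}^txBy)$, and the rank there is the right hand side. The form factors through $(\fb(X)/\fb(X-dv))^l$ in the first variable, and $L(X)^l$ maps onto this quotient. The same holds in the second variable.
\end{proof}

The proof of the asymptotic formula uses hypotheses (R) and (N) only through the next statement.

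\begin{Proposition}\label{local}
\begin{enumerate}
\item There is an integer $c_0\ge0$ such that $\ord_v\alpha\ge\ord_vB_\alpha-c_0$ for all $v\in S$ and $\alpha\in F_v^m$.
\item There is a real number $s$, with $0<s<1/2$, such that for all $v\in S$
$$Z_v=\sum_{\beta\in(F_v/\fo_v)^m}q^{-s\,\delta_v(B_\beta)/2}<\infty .$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Assume (R), and put $r=4m+1$. The linear map $\alpha\mapsto B_\alpha$ is injective, which gives (i). By compactness, when $\ord_v\beta=0$ some $r\times r$ minor of $B_\beta$ has bounded valuation. So if $\ord_v\beta=-j$, then $\delta_v(B_\beta)\ge rj\deg v-O(1)$ by \eqref{delta}. There are at most $q^{mj\deg v}$ such classes $\beta$, so any $s$ with $2m/r<s<1/2$ will do. The proof under (N) is longer and is given in the appendix.
\end{proof}

We fix $c_0$ and $s$ from now on.

\subsection{The periodic combinations}\label{SSigma}

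Let $\Sigma$ be the set of $\alpha\in K^m$ for which the function $x\mapsto\psi(\alpha\cdot Q(x))$ on $A^n$ factors through $(A/\fa)^n$ for some non-zero ideal $\fa$. For $\alpha\in\Sigma$, let $G(\alpha)$ be the mean of this function. Put $G(\alpha)=0$ for $\alpha\notin\Sigma$.

Suppose $p=2$. Since $d\varpi\neq0$, every element of $F$, of $K$, or of a completion of $F$ is uniquely of the form $x^2+\varpi y^2$. The \emph{Cartier operator} is given by $\CC(x^2+\varpi y^2)=y$. On $K$ and on each completion it is a continuous, open, surjective homomorphism of additive groups, whose kernel is the set of squares. The coefficient of $\varpi^{-1}$ in $z$ is the square of that in $\CC z$. Hence
\begin{equation}\label{cartier}
\psi(y^2z)=\psi(y\,\CC z)\qquad(y,z\in K).
\end{equation}

\begin{Lemma}\label{Sigma}
If $p$ is odd, $\alpha$ lies in $\Sigma$ if and only if $\alpha\cdot Q$ is rational. If $p=2$, it lies in $\Sigma$ if and only if $\alpha\cdot Q=Q_0+\ell^2$, with $Q_0$ rational and $\ell$ a linear form over $K$.
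\end{Lemma}

\begin{proof}
If $\alpha\in\Sigma$, then $\psi(B_\alpha(A^n,\fa A^n))=1$ for some $\fa\ne0$, so $B_\alpha\in M_n(F)$. Suppose then that $B_\alpha\in M_n(F)$, and let $z_i$ be the coefficient of $x_i^2$ in $\alpha\cdot Q$. We have $\alpha\in\Sigma$ exactly when each function $y\mapsto\psi(z_iy^2)$ is trivial on some non-zero ideal. For odd $p$ this holds, since $2z_i\in F$. For $p=2$, by \eqref{cartier}, it means that $\CC z_i\in F$, that is, $z_i\in F+K^{(2)}$.
\end{proof}

\section{The distribution of values}\label{Smain}

\subsection{The main theorem}

For test functions $f$ on $K^n$ and $\phi$ on $K^m$, put
$$J_f(\beta)=\int_{K^n}f(y)\psi(\beta\cdot Q(y))\,dy,\qquad
\sigma(f)=\int_{K^m}J_f(\beta)\,d\beta,\qquad
\mu(\phi)=\sum_{\alpha\in\Sigma}G(\alpha)\hat\phi(\alpha).$$
For $T\in K^\times$, let $|T|=\prod_v|T_v|_v$ be its module. We write $T\to\infty$ when every $|T_v|_v$ tends to infinity.

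\begin{Theorem}\label{main}
Assume {\rm(R)} or {\rm(N)}. The integral $\sigma(f)$ and the series $\mu(\phi)$ converge absolutely, and
$$\lim_{T\to\infty}\ |T|^{2m-n}\sum_{x\in A^n}f(T^{-1}x)\,\phi(Q(x))=q^{n(1-g)}\,\sigma(f)\,\mu(\phi).$$
\end{Theorem}

The proof is given in \S\ref{Scount} and \S\ref{Sproof}. In the rest of this section we draw the consequences.

\subsection{Positivity}

Call a point \emph{regular} if the differential of $Q$ is onto there (at each place, for a point of $K^n$). Orthogonality of characters gives
$$\sigma(f)=\lim_{X\to\infty}q^{m\deg X}\int_{Q(y)\in\fb(-X)^m}f(y)\,dy .$$
By the implicit function theorem, $\sigma(f)>0$ whenever $f\ge0$ and $f$ is positive at a regular zero of $Q$.

We recall that $m$ quadratic forms in more than $4m$ variables over a local function field have a non-zero common zero \cite{La,Na}. So regular zeros exist under (N). They also exist under (R) when $m=1$: apply the same result to a complement of the radical of the polar form.

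For the series $\mu$ we consider two situations together:
\begin{itemize}
\item[(a)] the system $Q=Q_0$ is rational, and $\lambda$ is the identity;
\item[(b)] $p=2$, $m=1$, $Q=Q_0+\ell^2$ as in Lemma~\ref{Sigma}, $\Sigma=F^{(2)}$, and $\lambda=\CC$.
\end{itemize}
In (a) we have $\Sigma=F^m$, because $\alpha\mapsto B_\alpha$ is injective and defined over $F$. For a maximal ideal $P$ of $A$, write $A_P$ for the completion.

\begin{Lemma}\label{positive}
In situation {\rm(a)} or {\rm(b)}, let $x_0\in A^n$. Suppose that for every $P$ there is a point $x_P\in A_P^n$, regular for $Q_0$, with $Q_0(x_P)=Q_0(x_0)$. Let $\xi\in Q(x_0)+\ker\lambda$. Then $\mu(1_{\xi+U})>0$ for all sufficiently small compact open subgroups $U$ of $K^m$.
\end{Lemma}

\begin{proof}
In both situations the characters of $K^m$ given by $\Sigma$ are the $z\mapsto\psi(\gamma\cdot\lambda z)$, for $\gamma\in F^m$. Put $\Phi(x)=\lambda(Q_0(x)-Q_0(x_0))$, and let $u(\gamma)$ be the mean of $\psi(\gamma\cdot\Phi(x))$ over $A^n$. Then
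$$\mu(1_{\xi+U})=\vol(U)\sum_{\gamma\in F^m\cap\lambda(U)^\perp}u(\gamma).$$
The coordinates of $\Phi(A^n)$ lie in a fractional ideal, hence in $\fa^\perp$ for some non-zero ideal $\fa$. Thus $u$ is a function on $(F/\fa)^m$. For small $U$, the compact open group $\lambda(U)^\perp$ is so large that $F^m\cap\lambda(U)^\perp$ maps onto $(F/\fa)^m$, with finite kernel. So our sum is a positive multiple of
$$\fS=\sum_{\gamma\in(F/\fa)^m}u(\gamma),$$
which converges absolutely by Theorem~\ref{main}.

By the Chinese remainder theorem, $u$ is multiplicative for the primary decomposition of $(F/\fa)^m$. Hence $\fS$ is an absolutely convergent product of the factors
$$\fS_P=\lim_{j\to\infty}\ \#(A/P^j)^m\ \vol\{x\in A_P^n:\Phi(x)\in(P^j\fa^\perp A_P)^m\},$$
where $A_P$ has volume $1$. As $x_P$ is regular, the image of Haar measure under $Q_0$ dominates a positive multiple of Haar measure near $Q_0(x_0)$. Since $\lambda$ is an open homomorphism, its image under $\Phi$ does the same near $0$. Therefore every $\fS_P$ is positive.
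\end{proof}

\subsection{Density}

If $\Sigma=0$ then $\mu(\phi)=\int\phi$. In this case, provided $Q$ has a regular zero, we say that its values are \emph{equidistributed}; they are then dense in $K^m$ by Theorem~\ref{main}. If $\Sigma$ contains some $\alpha\ne0$, there is a non-zero $a\in A$ with
$$\psi(a^2\alpha\cdot Q(x))=\psi(\alpha\cdot Q(ax))=1\qquad(x\in A^n),$$
and the values are not dense.

\begin{Corollary}\label{single}
Let $Q$ be a quadratic form over $K$ whose polar form has rank at least $5$ at each place of $S$. Suppose that $cQ$ is not rational for any $c\in K^\times$.
\begin{enumerate}
\item If $p=2$ and $cQ=Q_0+\ell^2$, with $c\in K^\times$, $Q_0$ rational and $\ell$ linear, then the closure of $Q(A^n)$ is $Q(A^n)+c^{-1}K^{(2)}$.
\item Otherwise the values of $Q$ are equidistributed in $K$.
\end{enumerate}
\end{Corollary}

\begin{proof}
If $\alpha\in K$ is non-zero and $B_\alpha$ is rational, then $B_\alpha$ is non-zero at every place, so $\alpha\in K^\times$. Thus (ii) follows from Lemma~\ref{Sigma}.

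In (i) we may take $c=1$. Then $\Sigma$ is an $F^{(2)}$-vector space between $F^{(2)}$ and $F$. If it contained $\varpi$, the coefficients of $\ell$ would lie in $F$ by Lemma~\ref{Sigma}, and $Q$ would be rational. So we are in situation (b). The set $\CC(Q(A^n))$ lies in a fractional ideal, so its inverse image $Q(A^n)+K^{(2)}$ is closed.

It remains to check the hypothesis of Lemma~\ref{positive} for every $x_0\in A^n$. If $x_0$ is not in the radical of the polar form, take $x_P=x_0$. If it is, add to $x_0$ a regular zero of $Q_0$ in $A_P^n$.
\end{proof}

\begin{Corollary}\label{systems}
Let $p$ be odd and let $Q$ be a nonsingular system of $m$ forms in $n>4m$ variables.
\begin{enumerate}
\item The set $Q(A^n)$ is dense in $K^m$ if and only if $\alpha\cdot Q$ is not rational for any non-zero $\alpha\in K^m$. The values are then equidistributed.
\item Suppose $Q$ is rational, and let $\Omega\subset K^n$ be a compact open set containing a regular zero. The number of zeros of $Q$ in $A^n\cap T\Omega$ is asymptotic to a positive constant times $|T|^{n-2m}$. In particular, the projective variety $Q=0$ satisfies weak approximation.
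\end{enumerate}
\end{Corollary}

\begin{proof}
Part (i) follows from Lemma~\ref{Sigma}. For (ii), use Lemma~\ref{positive} with $x_0=0$, and with $U$ so small that $U\cap Q(A^n)=\{0\}$. Weak approximation follows because $S$ and $\Omega$ are arbitrary.
\end{proof}

\section{Cells of small rank}\label{Scount}

This section is devoted to the following bound.

\begin{Proposition}\label{count}
Let $s'>s$. There is a constant $C$ such that, for every divisor $N\ge0$ and every integer $D\ge0$, each $0$-cell contains at most $Cq^{s'D}$ of the $N$-cells on which $\rho_N\le D$.
\end{Proposition}

\subsection{Convexity}\label{Sconvex}

We need an inequality of the kind met in minimal rank completion problems.

\begin{Lemma}\label{completion}
Let $b,b'$ be bilinear forms on a product $U\times W$ of finite-dimensional spaces. Suppose they agree on $U_0\times W$ and on $U\times W_0$, for subspaces $U_0\subset U$ and $W_0\subset W$. Then
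$$\rk b+\rk b'\ \ge\ \rk(b|_{U_0\times W})+\rk(b|_{U\times W_0})+\rk(b-b').$$
\end{Lemma}

\begin{proof}
Let $R,R',U_1$ be the kernels in $U$ of $b,b',b-b'$. The space $R+R'$ is orthogonal to $W_0$ for $b$, so its codimension is at least $\rk(b|_{U\times W_0})$. The space $R\cap R'$ is the kernel of $b|_{U_1\times W}$, and $U_1\supset U_0$. So its codimension in $U$ is at least $\rk(b-b')+\rk(b|_{U_0\times W})$. These two codimensions add up to $\rk b+\rk b'$.
\end{proof}

Applied to $\rho_N$, this lemma brings in ranks $\rho(X,Y;B_\alpha)$ with $X\ne Y$. We therefore average over such pairs. Fix an integer $h\ge1$, put $M=nh^2\deg\one$, and let $\bar\rho_N(\alpha)$ be the mean of
$$\rho(N+J,N-J;B_\alpha)$$
over the divisors $J$ with $|J_v|\le M$ for all $v$. This is still constant on $N$-cells, and
\begin{equation}\label{close}
|\bar\rho_N-\rho_N|\le nM\deg\one .
\end{equation}

\begin{Lemma}\label{convex}
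Let $N'=N+hv$, where $\deg N>2g-2+(M+h)\deg\one$. Let $\alpha,\alpha'$ lie in the same $N$-cell, and put $\beta=\varpi^{-2N'_v}(\alpha-\alpha')_v$. Then
$$\bar\rho_{N'}(\alpha)+\bar\rho_{N'}(\alpha')\ \ge\ 2\bar\rho_N(\alpha)+\delta_v(B_\beta)-1 .$$
\end{Lemma}

\begin{proof}
Write $r(J)=\rho(N+J,N-J;B_\alpha)$. For $J$ in the range of the average, put $X=N'+J$ and $Y=N'-J$. The forms attached to $\alpha$ and $\alpha'$ on $L(X)^n\times L(Y)^n$ agree as soon as $X$ is lowered to $X-2hv$, or $Y$ to $Y-2hv$. Their difference has rank $\delta_v(B_\beta)$, by Lemma~\ref{corner}. So Lemma~\ref{completion} gives
$$\rho(X,Y;B_\alpha)+\rho(X,Y;B_{\alpha'})\ \ge\ r(J-hv)+r(J+hv)+\delta_v(B_\beta).$$
Put $\Delta(J)=r(J+hv)-r(J)$, so that $|\Delta(J)|\le nh\deg v$ and
$$r(J-hv)+r(J+hv)-2r(J)=\Delta(J)-\Delta(J-hv).$$
When we sum over $-M\le J_v\le M$, all but $2h$ of the terms $\Delta$ cancel. The mean of this expression is therefore at least $-2nh^2\deg v/(2M+1)\ge-1$.
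\end{proof}

\subsection{A first count}

For $0\le N\le N'$, let $Z(N,N')$ be the supremum, over all $N$-cells, of
$$\sum_\alpha q^{-s(\rho_{N'}(\alpha)-\rho_N(\alpha))},$$
where $\alpha$ runs through representatives of the $N'$-cells inside the given one.

\begin{Lemma}\label{first}
For each $\eps>0$ there is $C_\eps$ such that $Z(N,N')\le C_\eps\,q^{\eps\deg(N'-N)}$ whenever $0\le N\le N'$.
\end{Lemma}

\begin{proof}
Put $Z_0=q^{s/2}\max_vZ_v$. This is finite by Proposition~\ref{local}, and does not depend on $h$. Choose $h$ with $Z_0\le q^{\eps h}$. Define $\bar Z$ like $Z$, with $\bar\rho$ in place of $\rho$. Both are submultiplicative along chains of divisors, and their ratio is bounded by \eqref{close}.

Let $N$ and $N'=N+hv$ be as in Lemma~\ref{convex}. In a given $N$-cell, pick $\alpha'$ minimizing $\bar\rho_{N'}$. For every $\alpha$ in that cell we get
$$\bar\rho_{N'}(\alpha)-\bar\rho_N(\alpha)\ \ge\ \tfrac12\bigl(\delta_v(B_\beta)-1\bigr).$$
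Distinct $N'$-cells give distinct classes $\beta\in(F_v/\fo_v)^m$. Hence $\bar Z(N,N+hv)\le Z_0$.

For general $N\le N'$, go from $N$ to $N'$ in three stages. First add places one at a time, until the degree condition of Lemma~\ref{convex} holds or $N'$ is reached. Then add divisors $hv$ for as long as possible. Finally add what remains. The first and last stages have bounded degree, so they contribute a bounded factor. The second has at most $\deg(N'-N)/h$ steps, each contributing at most $Z_0$ to $\bar Z$.
\end{proof}

\subsection{A gap}\label{Sgap}

Lemma~\ref{first} gives Proposition~\ref{count} up to a factor $q^{\eps\deg N}$. To remove it, we show that cells of small rank can branch only near the beginning and the end of the expansion.

\begin{Lemma}\label{gap}
Let $N\ge0$ and $\gamma\in\fb(0)$, with $\rho(N,N;\gamma)\le D$. Put $b=D+4g+1$. For each $v\in S$, if $\ord_v\gamma\ge2b$ then $\ord_v\gamma>2N_v-b$.
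\end{Lemma}

\begin{proof}
Suppose that $e=\ord_v\gamma$ satisfies $2b\le e\le2N_v-b$. Put $X=\lfloor(e+b)/2\rfloor v$ and $Y=\lceil(e+b)/2\rceil v$. Then $X,Y\le N$, and Lemma~\ref{corner} applies with $d=b$. It gives $\rho(X,Y;\gamma)=b\deg v>D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Put $b=2D+4g+1$ and define, coefficient by coefficient,
$$N_1=\min(N,b\one),\qquad N_2=\max(N_1,N-(b+c_0)\one).$$
Let $\alpha,\alpha'$ lie in one $N_1$-cell, with $\rho_N(\alpha),\rho_N(\alpha')\le D$. Each entry $\gamma$ of $B_{\alpha-\alpha'}$ lies in $\fb(-2N_1)$ and has $\rho(N,N;\gamma)\le2D$. Then $\ord_v\gamma\ge2N_v-b$ for every $v$: this is clear if $N_v<b$, and follows from Lemma~\ref{gap} otherwise. By Proposition~\ref{local}(i), $\alpha$ and $\alpha'$ lie in one $N_2$-cell.

Now sum $q^{-s\rho_N}$ over the $N$-cells with $\rho_N\le D$ in a given $0$-cell. Those in a given $N_1$-cell lie in a single $N_2$-cell. Since $\rho_{N_2}\ge\rho_{N_1}$, they contribute at most $Z(N_2,N)q^{-s\rho_{N_1}}$. The total is thus at most $Z(0,N_1)Z(N_2,N)$, while each term is at least $q^{-sD}$. Both $\deg N_1$ and $\deg(N-N_2)$ are $O(D+1)$, so Lemma~\ref{first} with a small $\eps$ finishes the proof.
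\end{proof}

\section{Proof of the main theorem}\label{Sproof}

Attach to $T$ the divisor $N$ with $T\fb(0)=\fb(N)$. Then $|T|=q^{\deg N}$, and each $N$-cell has volume $|T|^{-2m}$. Let $\CK$ be a finite union of $0$-cells containing the support of $\hat\phi$. The sum in Theorem~\ref{main} is
\begin{equation}\label{fourier}
\int_\CK\hat\phi(\alpha)\,\Theta_T(\alpha)\,d\alpha,\qquad
\Theta_T(\alpha)=\sum_{x\in A^n}f(T^{-1}x)\,\psi(\alpha\cdot Q(x)).
\end{equation}
Implied constants may now depend on $f$ and $\phi$.

\subsection{Large rank}

Fix $s'$ with $s<s'<1/2$ and put $\eta=1/2-s'$. By Proposition~\ref{count}, for all integers $D\ge0$,
\begin{equation}\label{tail}
\sum_{\substack{N\text{-cells in }\CK\\ \rho_N\ge D}}q^{-\rho_N/2}\ \ll\ q^{-\eta D},
\end{equation}
uniformly in $N\ge0$.

The function $f$ is a finite combination of indicator functions of cosets of some $\fb(-E)^n$. So $\Theta_T$ is a combination of sums over cosets of $L(N-E)^n$. We have $\rho_{N-E}\ge\rho_N-O(1)$, and Lemma~\ref{weyl} gives
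\begin{equation}\label{bounds}
\Theta_T(\alpha)\ll|T|^nq^{-\rho_N(\alpha)/2}.
\end{equation}
The same lemma, applied to a finite quotient of $\fb(-E)^n$, gives $J_f(\beta)\ll\prod_vq^{-\delta_v(B_{\beta_v})/2}$. Hence $\sigma(f)$ converges absolutely, by Proposition~\ref{local}(ii).

Take a finite subset of $\Sigma\cap\CK$. For large $N$ its elements lie in distinct $N$-cells, and for each of them $G(\alpha)$ is the mean of $\psi(\alpha\cdot Q)$ over $L(N)^n$. So $|G(\alpha)|\le q^{-\rho_N(\alpha)/2}$, and \eqref{tail} with $D=0$ shows that $\mu(\phi)$ converges absolutely.

\subsection{Bounded rank}

Let $\Sigma^+$ be the set of $\alpha\in\CK$ with $B_\alpha\in M_n(F)$. It contains $\Sigma\cap\CK$, and can be larger when $p=2$.

\begin{Lemma}\label{near}
Given $D$, there are a finite set $\Pi\subset\Sigma^+$ and a compact open subgroup $\CB$ of $K^m$ such that, for large $N$, every $\alpha\in\CK$ with $\rho_N(\alpha)\le D$ lies in $\Pi+T^{-2}\CB$.
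\end{Lemma}

\begin{proof}
Choose $E\ge0$ with $\dim L(E)>D$, and let $\gamma$ be an entry of $B_\alpha$. For $N\ge E$, there is a non-zero $a\in L(E)$ such that $a\gamma$ lies in
$$L(N)^\perp=A^\perp+\fb(-N).$$
Write $a\gamma=a'+\gamma'$ accordingly. We have $\res(\gamma'xy)=\res(\gamma\,(ax)\,y)$ for $x,y\in A$, so $\rho(N-E,N-E;\gamma')\le D$. For large $N$, Lemma~\ref{gap} puts $\gamma'$ in $\fb(2E+(D+4g+1)\one-2N)$.

There are finitely many possible $a$. So there are a fractional ideal $\mathfrak d$ and a divisor $E'$, independent of $N$ and $\alpha$, such that $B_\alpha$ is congruent to an element of $M_n(\mathfrak d)$ modulo $M_n(\fb(E'-2N))$. The set $\{B_\beta:\beta\in\CK\}$ is compact, and $M_n(\mathfrak d)$ is closed and discrete. For large $N$, that element must therefore be one of the finitely many points of their intersection. We conclude by Proposition~\ref{local}(i).
\end{proof}

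\begin{Lemma}\label{major}
Let $\alpha\in\Sigma^+$ and let $\CB\subset K^m$ be compact. For large $N$ and all $\beta\in\CB$,
$$\Theta_T(\alpha+T^{-2}\beta)=q^{n(1-g)}\,|T|^n\,G(\alpha)\,J_f(\beta).$$
\end{Lemma}

\begin{proof}
Put $\chi(x)=\psi(\alpha\cdot Q(x))$ and $f_\beta(y)=f(y)\psi(\beta\cdot Q(y))$. The left hand side is $\sum_x\chi(x)f_\beta(T^{-1}x)$. Choose $E$ so that all the $f_\beta$ are invariant under $\fb(-E)^n$. For large $N$, each coset of $\fb(N-E)^n$ meets $A^n$ in a coset of $L(N-E)^n$, and the number of these points is $q^{n(1-g)}$ times the volume of $\fb(N-E)^n$. So it suffices to show that $\chi$ has mean $G(\alpha)$ on every coset of $L(N-E)^n$ in $A^n$.

This is clear if $\alpha\in\Sigma$, since for any non-zero ideal $\fa$ the space $L(N-E)$ maps onto $A/\fa$ when $N$ is large. Suppose $\alpha\notin\Sigma$. As $B_\alpha$ is rational, there is a non-zero ideal $\fa$ such that
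$$\chi(x+y)=\chi(x)\chi(y)\qquad(x\in A^n,\ y\in\fa A^n).$$
Since $\chi$ is not periodic, $\chi(y)\neq1$ for some $y\in\fa A^n$. Once $y$ lies in $L(N-E)^n$, all the means vanish, and so does $G(\alpha)$.
\end{proof}

We can now finish. Fix $D$, and let $\Pi$ and $\CB$ be as in Lemma~\ref{near}. They may be enlarged at will. By absolute convergence we can therefore arrange that
$$\Bigl|\,\sigma(f)\mu(\phi)-\sum_{\alpha\in\Pi}G(\alpha)\hat\phi(\alpha)\int_\CB J_f(\beta)\,d\beta\,\Bigr|\le q^{-\eta D}.$$
For large $N$, the sets $\alpha+T^{-2}\CB$ with $\alpha\in\Pi$ are disjoint, lie in $\CK$, and $\hat\phi$ is constant on each. Lemma~\ref{major} evaluates their contribution to \eqref{fourier}. On the rest of $\CK$ we have $\rho_N>D$, and we use \eqref{tail} and \eqref{bounds}. Thus, for large $N$,
$$|T|^{2m-n}\int_\CK\hat\phi(\alpha)\Theta_T(\alpha)\,d\alpha=q^{n(1-g)}\sigma(f)\mu(\phi)+O(q^{-\eta D}),$$
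with a constant independent of $D$. As $D$ is arbitrary, Theorem~\ref{main} is proved.\qed

\section{Appendix: nonsingular systems}

We prove Proposition~\ref{local} under hypothesis (N). Fix $v\in S$, write $\fo=\fo_v$ and $\fp=\fp_v$, and put $q_v=\#k_v$. A matrix with $c$ columns is \emph{primitive} if it has entries in $\fo$ and rank $c$ modulo $\fp$.

\subsection{Restriction to a kernel}

For an $n\times c$ matrix $V$, let $\theta_V$ be the linear map $\beta'\mapsto{}^tVB_{\beta'}V$ on $F_v^m$.

\begin{Lemma}\label{kernel}
If $\beta\ne0$, and $V$ has rank $c$ with $B_\beta V=0$, then $\theta_V$ has rank at least $c$. Moreover, there is an integer $\kappa\ge1$ with the following property: if $\beta$ and $V$ are primitive and $B_\beta V\equiv0\bmod\fp^\kappa$, then the matrix of $\theta_V$ has a $c\times c$ minor of valuation at most $\kappa$.
\end{Lemma}

\begin{proof}
Suppose $\theta_V$ has rank less than $c$. Since $p$ is odd, the restrictions of the $Q_i$ to the column space of $V$ span a space of dimension less than $c$. So they have a non-zero common zero $x$ over $\overline F_v$. But $B_\beta(x,\cdot)=0$, which contradicts nonsingularity. If no $\kappa$ existed, a limit of counterexamples would contradict the first assertion, since primitive matrices form a compact set.
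\end{proof}

As $m<n$, it follows that $B_\beta\neq0$ for $\beta\ne0$. This proves part (i) of the proposition.

\subsection{Counting by corank}

For primitive $\beta$ and $j\ge1$, let $c_j(\beta)$ be the number of elementary divisors of $B_\beta$ of valuation at least $j$. It is non-increasing in $j$, and depends only on $\beta$ modulo $\fp^j$.

\begin{Lemma}\label{lifts}
Let $j>d\ge\kappa$. A primitive class modulo $\fp^j$ with $c_{j-d}=c$ has at most $q_v^{(m-c)d+\kappa}$ lifts modulo $\fp^{j+d}$ with $c_{j+d}=c$.
\end{Lemma}

\begin{proof}
We may assume $c>0$. Fix one such lift $\beta$, and let $\beta_1=\beta+\varpi^j\beta'$ be another. The Smith normal forms of $B_\beta$ and $B_{\beta_1}$ provide primitive $n\times c$ matrices $V,V_1$ with
$$B_\beta V\equiv B_{\beta_1}V_1\equiv0\bmod\fp^{j+d}.$$
Since $B_\beta$ is symmetric, we get ${}^tVB_{\beta'}V_1\equiv0\bmod\fp^d$.

We also have $B_\beta V_1\equiv0\bmod\fp^j$, and the remaining $n-c$ elementary divisors of $B_\beta$ have valuation less than $j-d$. So the columns of $V_1$ lie in the span of those of $V$ modulo $\fp^d$. As $V_1$ is primitive, the two spans agree modulo $\fp^d$. Hence $\theta_V(\beta')\equiv0\bmod\fp^d$, and Lemma~\ref{kernel} bounds the number of such $\beta'$ as claimed.
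\end{proof}

Fix $d\ge\kappa$, and sort the primitive classes modulo $\fp^{Hd}$ by the sequence $(c_d,c_{2d},\dots,c_{Hd})$. There are at most $(H+1)^n$ such sequences. For a given one, build $\beta$ in $H$ steps, from modulus $\fp^{id}$ to modulus $\fp^{(i+1)d}$. Lemma~\ref{lifts} applies whenever $i\ge2$ and $c_{(i-1)d}=c_{(i+1)d}$, which excludes at most $2n+2$ steps. So the number of classes with the given sequence is
$$\ll_d\ \prod_{i=1}^{H-1}q_v^{(m-c_{id})d+\kappa}.$$
On the other hand $\sum_{j=1}^{Hd}c_j\le nd+d\sum_{i=1}^{H-1}c_{id}$. Taking $d$ large, we obtain for every $\eps>0$ and every $e\ge1$
$$\sum_{\substack{\beta\bmod\fp^e\\ \text{primitive}}}q_v^{\,c_1(\beta)+\dots+c_e(\beta)}\ \ll_\eps\ q_v^{(m+\eps)e}.$$
By \eqref{delta}, we have $\delta_v(\varpi^{-e}B_\beta)=(ne-c_1-\dots-c_e)\deg v$. For $0<s<1/2$, this gives
$$Z_v\ \ll_\eps\ \sum_{e\ge0}q_v^{(m+\eps-sn/2)e}.$$
Since $n>4m$, we can choose $s$ with $2m/n<s<1/2$, and the series then converges for small $\eps$. This proves part (ii) of Proposition~\ref{local}.\qed

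\end{document}
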